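# A (5/4 + ε)-approximation and faster exact algorithms for the TBR and rSPR distances

Claude

*Autonomous unpublished manuscript*

**Abstract.** The unrooted hybrid number of two binary phylogenetic trees equals their tree bisection and reconnection (TBR) distance. The best known approximation ratio for this distance has been 3 since 2009. For its rooted counterpart, the rSPR distance, it has been 2 since 2016. We give a deterministic polynomial-time $(5/4+\varepsilon)$-approximation for both. The main tool is a tight bound on the cost of untangling independent random subforests of a tree. We also compute either distance $k$ exactly in time $O(1.273^k)+n^{O(1)}$, where the best previous bases were $2.846$ for TBR and $1.619$ for rSPR. If the Exponential Time Hypothesis fails, as recently announced, we obtain every base greater than 1.

## 1. Introduction

Huber, Linz and Moulton [7] characterized the unrooted hybrid number of two binary trees as the minimum weight of a cherry picking sequence. This number equals the TBR distance [8, Theorem 3], and they asked whether their characterization could lead to better algorithms for it. We give such algorithms by a different route.

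The TBR distance is the minimum number of blocks in an *agreement forest* of the two trees, minus one [1]. The same holds for rooted trees and the rooted subtree prune and regraft (rSPR) distance [2]. We call the number of blocks minus one the *cost* of the forest. We write $k$ for the minimum cost and $n$ for the number of leaves. Both problems are APX-hard; see [13, 14] for their history.

The table compares our results with the best previous ones known to us. Here $\varphi=(1+\sqrt5)/2$, and $O^*$ hides polynomial factors.

| Problem | Previous best | This paper |
|---|---|---|
| TBR, approximation ratio | $3$ (Whidden and Zeh [18]) | $5/4+\varepsilon$ |
| rSPR, approximation ratio | $2$ (Schalekamp et al. [16]; also [6, 14]) | $5/4+\varepsilon$ |
| TBR, exact | $O^*(2.846^k)$ (Mestel et al. [13]) | $O^*(1.273^k)$ |
| rSPR, exact | $O^*((\varphi+\varepsilon)^k)$ (Shi et al. [17]) | $O^*(1.273^k)$ |

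Each theorem below holds for both rooted and unrooted binary trees. The number $t\ge2$ of input trees is fixed, and implicit constants may depend on it.

**Theorem 1.** For every $\varepsilon>0$, an agreement forest of two trees with cost at most $(5/4+\varepsilon)k$ can be computed deterministically in time $2^{O(1/\varepsilon)}n^{O(1)}$. For $t$ trees, the same holds with ratio $(t+3)/4+\varepsilon$.

For $t\ge3$, the previous ratios were 3 for rooted trees and 4 for unrooted trees [5]. Theorem 1 improves them for $t\le8$ and $t\le12$, respectively.

**Theorem 2.** The TBR or rSPR distance $k$ of two trees can be computed deterministically in time
$$\varphi^{k/2}\,2^{O(k^{3/4}\log k)}+n^{O(1)}=O(1.273^k)+n^{O(1)}.$$

**Theorem 3.** Suppose that, for all fixed $d$ and $\delta>0$, $d$-SAT on $N$ variables can be decided in time $O(2^{\delta N})$. Then, for every fixed $\varepsilon>0$, the minimum cost $k$ for $t$ trees can be computed in time $O(2^{\varepsilon k})+n^{O(1)}$.

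The hypothesis of Theorem 3 is equivalent to the failure of the Exponential Time Hypothesis [9], which was announced in October 2026 [15]; see also [3]. We have not verified that result. Theorems 1 and 2 do not depend on it.

**Methods and credit.** For Theorem 1, we cut one tree into small pieces and solve a configuration linear program related to that of Olver et al. [14]. We then choose a forest in each piece independently. These forests may overlap in the second tree. Our main technical result, Theorem 5, shows that removing the overlaps raises the expected cost by at most one quarter. Its proof borrows the idea of moving through a simplex from the analysis of multiway cut [4, 10].

Theorem 2 separates two colours of leaves, as in [13, 17]. Marker leaves and a golden-ratio bound for such separations appear in [17]. The new ingredient is a sweep through many small pieces that remembers only about half of the cuts at any time.

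## 2. Preliminaries

A *binary forest* on $X$ is an acyclic graph whose vertices of degree at most one, the *leaves*, are the elements of $X$, and whose other vertices have degree three. The input consists of binary trees $T_1,\dots,T_t$ on $X$.

In the *rooted variant*, each component has a root leaf, and edges are directed away from it. All input trees then have the same root leaf $\rho$. This is the standard convention for rSPR [2].

The *span* $T[A]$ is the smallest subtree of $T$ containing $A$. A family of leaf sets is *convex on $T$* if their spans exist and are pairwise vertex-disjoint.

A set $A$ *agrees* if its spans in the inputs are homeomorphic, by homeomorphisms that fix $A$ and, in the rooted variant, preserve directions. This is the usual condition that the restrictions to $A$ are equal. An *agreement forest* is a partition of $X$ into agreeing blocks that is convex on every input.

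Equality of trees is easy to test, so we assume $k\ge1$. We use four elementary facts.

* **(F1)** Subsets of an agreeing set agree. A partition of an agreeing set that is convex on one input is convex on all inputs. Indeed, the homeomorphisms map spans to spans.
* **(F2)** Deleting $j$ edges from a tree gives a convex partition of its leaves into at most $j+1$ blocks. Every convex partition with $j+1$ blocks arises by deleting $j$ edges: grow the spans into disjoint subtrees covering all vertices.
* **(F3)** Splitting an agreement forest along an edge of an input tree gives an agreement forest with at most one more block. Restricting the trees to a subset of the leaves does not increase $k$.
* **(F4)** A binary tree on $n$ leaves can be divided into components of at most $L$ vertices by deleting $O(n/L)$ edges. Root it at a leaf and repeatedly detach a lowest subtree with at least $L/2$ vertices.

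Linear kernels for these problems are known [1, 2, 11]. We need to lift non-optimal solutions as well, so we include a proof.

**Lemma 4.** In polynomial time, the instance can be reduced to one with the same minimum cost $k$ and with $O(k)$ leaves. Every agreement forest of the reduced instance can be converted, in polynomial time, into one of the original instance with no greater cost.

*Proof.* A *common chain* is a sequence of leaves other than $\rho$ whose neighbours, in every tree, are distinct and form a path in the given order. In the rooted variant, this path must be directed from first to last. Apply the following rules exhaustively.

1. If two leaves other than $\rho$ have a common neighbour in every tree, delete one of them.
2. If there is a common chain of length $12t+1$, delete one of its interior leaves.

By (F3), neither rule increases $k$. To undo Rule 1, add the deleted leaf to its partner's block.

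To undo Rule 2, let $F$ be an agreement forest of the reduced trees, whose chain is $x_1,\dots,x_{12t}$. In each tree, two edges join the chain and its path to the rest of the tree.

Suppose that more than $2t$ blocks meet the chain. Split $F$ along these $2t$ edges. Now the blocks meeting the chain are contained in it, and no other span meets its path. Merge these blocks into one. The result is an agreement forest with no greater cost.

We may therefore assume that at most $2t$ blocks meet the chain. Each edge lies on at most two of the paths between consecutive chain leaves. By (F2), the chain thus consists of at most $4t-1$ runs of consecutive leaves in a common block. Some block contains four consecutive leaves $x_{i-1},x_i,x_{i+1},x_{i+2}$.

The homeomorphisms for this block match the edges joining the neighbours of $x_i$ and $x_{i+1}$. Attach a new leaf to this edge in each tree and add it to the block. After renaming the chain leaves in order, we have an agreement forest of the trees before the reduction. Thus both rules preserve $k$.

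For the size bound, take an optimal forest of the fully reduced instance. In each tree, its spans have at most $2k$ vertices of degree two in total. Indeed, following the third edge at such a vertex leads to an end of one of the $k$ deleted edges in (F2), and different vertices lead to different ends.

For each block $A$, let $U_A$ be the common undirected tree obtained from its spans by suppressing all degree-two vertices. Mark an edge of $U_A$ if it is subdivided in some span or is incident with $\rho$. At most $2tk+1$ edges are marked in total.

Call an internal vertex of $U_A$ *exceptional* if it meets a marked edge or is not adjacent to exactly one leaf. By Rule 1, every vertex adjacent to two or more leaves meets a marked edge. In a binary tree, there are at least as many such vertices as internal vertices adjacent to no leaf. Hence there are $O(k)$ exceptional vertices.

The other internal vertices form $O(k)$ paths. Each gives a common chain, so has at most $12t$ vertices. Finally, $|A|$ exceeds the number of internal vertices of $U_A$ by at most two. Summing over the $k+1$ blocks proves the bound. ∎

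## 3. Untangling independent random forests

Let $P$ be a partition of the leaves of a tree $T$. Define its *repair cost*
$$h_T(P)=\min\{|Q|-|P| : Q\text{ refines }P\text{ and is convex on }T\}.$$
For a family $P$ of leaf sets, $T[P]$ denotes the union of their spans.

**Theorem 5.** Let $T$ be any tree whose leaves are partitioned into classes $Y_1,\dots,Y_m$. Let $P_1,\dots,P_m$ be independent random partitions of the respective classes, each convex on $T$. Suppose that
$$\sum_i\Pr\bigl[v\in T[P_i]\bigr]\le1\qquad\text{for every vertex }v.$$
Then $P=P_1\cup\dots\cup P_m$ satisfies
$$\mathbb E\,h_T(P)\le\tfrac14\bigl(\mathbb E|P|-1\bigr).$$

The constant $1/4$ is best possible. Take a binary tree whose $2j$ leaves form $j$ cherries, and two classes that each contain one leaf of every cherry. Let each class be a single block with probability $1/2$, and all singletons otherwise. Then $\mathbb E|P|-1=j$. With probability $1/4$ both classes are single blocks. In that case every cherry needs a cut, so $h_T(P)\ge j-1$.

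Theorem 5 is trivial for $m=1$, so assume $m\ge2$.

### 3.1 A priority rule

We need a rule for choosing among the classes that claim a vertex. Draw a uniformly random order of the classes and an independent uniform $\theta\in(0,1)$.

For a probability vector $y\in\mathbb R^m$, let $d(y)$ be its largest coordinate minus its second largest, and put
$$\mu(y)=\frac1{1+d(y)}.$$
If $\theta>\mu(y)$, *promote* the class with the largest coordinate to the front of the order. This class is unique, since $d(y)>0$ in that case. Given a nonempty set of *present* classes, the *winner* is the first present class in the resulting order.

Now fix $y$ and number the classes so that $y_1\ge y_2\ge\dots\ge y_m$. Let each class $i$ be present with probability $y_i$, independently of the other classes and of the rule's randomness. Define:

* $W_i$, the probability that no other present class precedes $i$ after any promotion;
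* $N_i=\prod_{l\ne i}(1-y_l)$, the probability that no other class is present;
* $B$, the probability that some present class precedes class 1 before any promotion;
* $\kappa_1=1$, $\kappa_2=-1$, and $\kappa_i=0$ for $i\ge3$.

**Lemma 6.** For all $i,j$, with $\mu=\mu(y)$,
$$D_{ij}:=W_i+(W_j-N_j)+|\kappa_i-\kappa_j|\,y_1\mu^2B\ \le\ \frac54.$$

The three terms will account for a winner leaving, a winner being displaced, and a change in promotion.

*Proof.* Put $p=y_1$, $z=1-y_1-y_2$ and $\nu=p\mu$. Since $1+d(y)=2p+z$ and $d(y)\le p$,
$$2\nu=1-z\mu,\qquad 0\le1-\mu\le\nu\le p,\qquad \mu\ge\frac1{1+p}.\tag{1}$$

We have $W_1=1-\mu B$. Generate the random order by independent uniform numbers in $[0,1]$. Promotion cannot help a class $i\ne1$, so
$$W_i\le\int_0^1\prod_{l\ne i}(1-xy_l)\,dx\le\int_0^1\prod_{l\ne1}(1-xy_l)\,dx=1-B\le W_1.\tag{2}$$

For $i\le j$ we have $D_{ij}-D_{ji}=N_i-N_j\ge0$. It therefore suffices to treat $i\le j$.

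**Case $j=1$.** Then $i=1$. We have $B\ge(1-N_1)/2$ and $1-N_1\le1-p$. By (1),
$$D_{11}-1=(1-N_1)-2\mu B\le(1-N_1)(1-\mu)\le(1-p)p\le\tfrac14.$$

For $j\ge2$, let $q$ be the probability that some class other than $1$ and $j$ is present. The quantity $W_j-N_j$ is the probability that some class other than $j$ is present and $j$ precedes all such classes. Conditioning on whether class 1 is present gives
$$W_j-N_j\le p\mu\Bigl(\frac{1-q}2+\frac q3\Bigr)+(1-p)\frac q2.$$
Together with (2), this yields
$$D_{ij}-1\le-\mu B\bigl(1-|\kappa_i-\kappa_j|\nu\bigr)+\frac\nu2+q\Bigl(\frac{1-p}2-\frac\nu6\Bigr).\tag{3}$$

**Case $j\ge3$.** Here $|\kappa_i-\kappa_j|\le1$. Also $B\ge q/2$. Dropping the term $-q\nu/6$ from (3), we get
$$D_{ij}-1\le\frac\nu2+\frac q2\bigl(1-p-\mu(1-\nu)\bigr)=\frac\nu2+\frac q2(1-\mu)(1-p-\nu).$$
By (1), we have $0\le1-\mu\le\nu$, $\;1-p-\nu\le1-2\nu$ and $1-2\nu\ge0$. Therefore
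$$D_{ij}-1\le\frac\nu2+\frac{\nu(1-2\nu)}2=\nu(1-\nu)\le\frac14.$$

**Case $j=2$.** Use $|\kappa_i-\kappa_j|\le2$, $\;2\nu=1-z\mu$ and $q\le z$ in (3):
$$
\begin{aligned}
D_{i2}-\frac54&\le-z\Bigl(\mu^2B+\frac\mu4\Bigr)+q\Bigl(\frac{1-p}2-\frac\nu6\Bigr)\\
&\le q\Bigl(\frac{1-p}2-\frac{p\mu}6-\frac\mu4-\mu^2B\Bigr).
\end{aligned}\tag{4}
$$
The formula for $B$ in (2) gives
$$B\ge1-\int_0^1e^{-x(1-p)}\,dx\ge\frac{1-p}2-\frac{(1-p)^2}6\ge\frac{1-p}3.$$
Since $\mu\ge1/(1+p)$, the last bracket in (4) is at most
$$\frac{1-p}2-\frac p{6(1+p)}-\frac1{4(1+p)}-\frac{1-p}{3(1+p)^2}=-\frac{1-5p+8p^2+6p^3}{12(1+p)^2}.$$
This is negative, because $1-5p+8p^2$ has negative discriminant. ∎

### 3.2 Proof of Theorem 5

Root $T$ at any vertex.

**Step 1: make every expected load equal to one.** We enlarge the span of each block $A$ to a subtree $S_A$, starting from $S_A=T[A]$. Say that class $i$ is *present at $v$* if one of its subtrees contains $v$, and let $y_i(v)$ be the probability of this event. At every leaf, $\sum_i y_i(v)=1$ already.

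Process the non-leaf vertices from the bottom up. When $v$ is reached, $\sigma=\sum_i y_i(v)\le1$. If $\sigma<1$, fix a child $u$. Since $\sum_i y_i(u)=1$, the expected number $\gamma$ of classes present at $u$ and absent at $v$ is at least $1-\sigma$. Each such class adds $v$ to its subtree containing $u$, independently with probability $(1-\sigma)/\gamma$. This makes $\sum_i y_i(v)=1$.

At the end, every $y(v)$ is a probability vector. Different classes are still independent, and subtrees of the same class are still disjoint.

For a non-root vertex $u$, let $\delta_u$ be the expected number of subtrees containing $u$ but not its parent. Every subtree has one highest vertex, and the expected number of subtrees containing the root is one. Hence
$$\sum_u\delta_u=\mathbb E|P|-1.\tag{5}$$

**Step 2: label the vertices.** Draw one order and one $\theta$, independently of the subtrees. At each vertex $v$, apply the priority rule with vector $y(v)$. Let $\ell(v)$ be the block of the winning class whose subtree contains $v$. If no class is present, put $\ell(v)=\bot$.

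Every leaf is labelled by its own block. The maximal connected sets with a common label other than $\bot$ therefore induce a convex refinement $Q$ of $P$. Counting these sets by their highest vertices gives
$$|Q|-1\le\#\bigl\{u\text{ non-root}:\ \ell(u)\notin\{\bot,\ell(\operatorname{parent}u)\}\bigr\}.$$
We will show, for every vertex $u$ with parent $v$, that
$$\Pr\bigl[\ell(u)\notin\{\bot,\ell(v)\}\bigr]\le\tfrac54\delta_u.\tag{6}$$
With (5), this gives $\mathbb E|Q|-1\le\frac54(\mathbb E|P|-1)$, which proves the theorem.

**Step 3: move continuously from $u$ to $v$.** Let $\alpha_i$ and $\beta_i$ be the blocks of class $i$ whose subtrees contain $u$ and $v$, respectively, with value $\bot$ if there is none. Put
$$a_i=\Pr[\alpha_i\ne\bot,\ \beta_i=\bot],\qquad b_i=\Pr[\alpha_i=\bot,\ \beta_i\ne\bot],$$
and let $c_i$ be the probability that $\alpha_i$ and $\beta_i$ are two different blocks. Then $y_i(v)-y_i(u)=b_i-a_i$. Consequently,
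$$\eta:=\sum_i a_i=\sum_i b_i,\qquad \delta_u=\eta+\sum_i c_i.$$

Give each class an independent uniform time $\tau_i\in(0,1)$. At time $s\in[0,1]$, class $i$ holds $\alpha_i$ if $s<\tau_i$, and $\beta_i$ otherwise. It is present if it holds a block. At time $s$, the classes are thus present independently, with probability vector
$$y^s=(1-s)\,y(u)+s\,y(v).$$
Define a label at time $s$ by the priority rule for $y^s$, using the same order and $\theta$.

This label starts at $\ell(u)$ and ends at $\ell(v)$. Call a change of label a *loss* if the old label is not $\bot$. The event in (6) forces a loss, so it suffices to bound the expected number of losses.

The label can change only at a time $\tau_i$ or when $\mu(y^s)$ crosses $\theta$. In particular, a change in which coordinate is largest has no effect, because there $\mu=1>\theta$. Almost surely, these times are finite in number and distinct.

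Divide $[0,1]$ into finitely many intervals on which the order of the coordinates of $y^s$ is constant. On each interval, number the classes and use the notation of Section 3.1 for $y^s$. We compute the rate of losses at time $s$.

* Given $\tau_i=s$, class $i$ causes a loss in two ways. It may give up a block while winning, which has probability $(a_i+c_i)W_i$. It may become present and displace a winner, which has probability $b_i(W_i-N_i)$. Both formulas use the independence of the classes.
* Since $\theta$ is uniform, crossings occur with density
$$\Bigl|\frac{d}{ds}\mu(y^s)\Bigr|=\mu^2\Bigl|\sum_i\kappa_i(b_i-a_i)\Bigr|.$$
A crossing causes a loss exactly when class 1 is present and another present class precedes it in the original order. This has probability $y^s_1B$.

If $\eta=0$, the total rate is at most $\sum_i c_i=\delta_u$. Otherwise,
$$\sum_i\kappa_i(b_i-a_i)=\sum_{i,j}\frac{a_ib_j}{\eta}(\kappa_j-\kappa_i).$$
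By the triangle inequality and Lemma 6, the total rate is then at most
$$\sum_i c_i+\sum_{i,j}\frac{a_ib_j}{\eta}D_{ij}\le\sum_i c_i+\frac54\eta\le\frac54\delta_u.$$
Integrating over $s\in[0,1]$ proves (6). ∎

## 4. The approximation algorithm: proof of Theorem 1

By Lemma 4, assume $n=O(k)$. Let $L$ be an integer to be chosen below.

**Cutting the trees.** Apply (F4) to each $T_s$, and let $\mathcal C_s$ be the resulting partition of $X$. Call the blocks $X_1,\dots,X_m$ of $\mathcal C_1$ the *classes*.

A *configuration* of class $i$ is a partition of $X_i$ into agreeing sets such that, for every $s$, it is convex on $T_s$ and each of its blocks lies within a block of $\mathcal C_s$. By (F2), each class has at most $2^L$ configurations, and we can list them.

**The linear program.** Use a variable $x_{i,C}\ge0$ for each configuration $C$ of class $i$. Minimize $\sum_{i,C}|C|\,x_{i,C}$ subject to
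$$\sum_Cx_{i,C}=1\quad\text{for all }i,$$
$$\sum_{i,C:\ v\in T_s[C]}x_{i,C}\le1\quad\text{for all }s\ge2\text{ and }v\in V(T_s).$$
Splitting an optimal agreement forest along all the deleted edges gives a feasible integral solution. By (F3), the optimum $Z$ satisfies
$$Z-1\le k+O(n/L)=\bigl(1+O(1/L)\bigr)k.\tag{7}$$

**Rounding.** Independently for each class $i$, choose the configuration $P_i=C$ with probability $x_{i,C}$. The partition $P=\bigcup_iP_i$ has agreeing blocks, is convex on $T_1$, and has expected size $Z$.

Fix $s\ge2$. For $Y\in\mathcal C_s$, let $P_Y$ consist of the blocks of $P$ inside $Y$, and put $h_{s,Y}=h_{T_s[Y]}(P_Y)$. Theorem 5 applies to $T_s[Y]$, with the nonempty sets $X_i\cap Y$ as classes. Thus
$$\sum_{Y\in\mathcal C_s}\mathbb E\,h_{s,Y}\le\frac14\sum_{Y\in\mathcal C_s}\bigl(\mathbb E|P_Y|-1\bigr)\le\frac{Z-1}4.\tag{8}$$
An optimal repair of $P_Y$ can be found by trying the at most $2^L$ edge subsets of $T_s[Y]$. Since $\mathcal C_s$ is convex on $T_s$, these repairs together give a refinement $Q_s$ of $P$ that is convex on $T_s$.

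**Output.** Return the common refinement $F$ of $Q_2,\dots,Q_t$. For two trees, this is simply $Q_2$.

We check that $F$ is an agreement forest. Let $A\in P$. By (F1) and (F2), each $Q_s$ divides $A$ by deleting edges of $T_1[A]$, one edge for each additional block. The partition $F$ divides $A$ by deleting all these edges. Its blocks within $A$ therefore agree and have disjoint spans in every tree. Blocks coming from different members of $P$ have disjoint spans in $T_1$ by the convexity of $P$, and in $T_s$ by that of $Q_s$.

The same description shows that the cost of $F$ is at most
$$\Phi=|P|-1+\sum_{s\ge2}\ \sum_{Y\in\mathcal C_s}h_{s,Y}.$$
By (7) and (8), a suitable $L=O(1/\varepsilon)$ gives
$$\mathbb E\,\Phi\le\frac{t+3}4(Z-1)\le\Bigl(\frac{t+3}4+\varepsilon\Bigr)k.$$

**Derandomization.** The restriction of $P_i$ to $Y$ is a convex partition of $X_i\cap Y$. By (F2), it has at most $4^{|X_i\cap Y|}$ possible values, since a binary tree on $r$ leaves has fewer than $2r$ edges. Hence $P_Y$ has at most $4^L$ possible values.

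By independence, we can therefore compute $\mathbb E\,\Phi$ exactly in time $2^{O(L)}n^{O(1)}$, also after some configurations have been fixed. Fix $P_1,P_2,\dots$ in turn without increasing this conditional expectation. The resulting forest meets the bound, and the total time is $2^{O(1/\varepsilon)}n^{O(1)}$. ∎

## 5. The exact algorithm: proof of Theorem 2

Again assume $n=O(k)$. For binary forests $G,H$ on the same leaf set, let $\operatorname{opt}(G,H)$ be the minimum number of blocks in an agreement forest.

### 5.1 Reduction to small components

To *cut* an edge $uv$ is to replace it by edges $up$ and $qv$, where $p,q$ are new leaves. In the rooted variant, directions are inherited and $p$ is always on the tail side.

**Lemma 7.** Let $G'$ result from cutting an edge $e$ of $G$. Let $H_0$ be $H$ with two new isolated leaves $p,q$. Let $H'$ range over all ways of cutting an edge of $H$ with new leaves $p,q$. Then
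$$\operatorname{opt}(G,H)=\min\Bigl\{\operatorname{opt}(G',H_0)-2,\ \min_{H'}\operatorname{opt}(G',H')-1\Bigr\}.$$

*Proof.* Take an optimal forest for $(G,H)$. If no span contains $e$, add the singletons $\{p\}$ and $\{q\}$ to obtain a forest for $(G',H_0)$. Otherwise $e$ lies in some $G[A]$. Choose an interior point of $e$ that the homeomorphism to $H[A]$ maps to an interior point of an edge. Cutting at these two points gives a forest for some $(G',H')$ with one more block.

Conversely, $p$ and $q$ are singletons in every forest for $(G',H_0)$, and can be removed. In a forest for $(G',H')$, they lie in different blocks. Identifying $p$ with $q$ glues the two spans, and their homeomorphisms, together. Removing $p,q$ from the merged block gives a forest for $(G,H)$ with at least one block fewer. ∎

Use (F4) with $L=\lceil n^{1/4}\rceil$ to choose $O(n^{3/4})$ edges in each input tree. Apply Lemma 7 to them in turn, exchanging the roles of the forests as needed and skipping edges already cut. Each application has $O(n)$ branches.

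We obtain $2^{O(n^{3/4}\log n)}$ pairs $(G,H)$. Each has $O(n)$ leaves and $O(n^{3/4})$ components, each component having $O(n^{1/4})$ vertices. Each pair also has a known offset $g=O(n^{3/4})$, and $k+1$ is the minimum of $\operatorname{opt}(G,H)-g$ over all pairs.

For such a pair and $K=O(n)$, we will decide whether $\operatorname{opt}(G,H)\le K$ in time
$$\varphi^{K/2}\,2^{O(n^{3/4}\log n)}.\tag{9}$$
Testing all pairs with $K=j+1+g$, for $j=0,1,2,\dots$ until one succeeds, then proves Theorem 2.

### 5.2 Stable sets

For $R\subseteq V(H)$, colour $R$ red and the other vertices blue. Let $\partial R$ be the number of edges with differently coloured ends. Call $R$ *stable* if every internal vertex has at least two neighbours of its own colour.

**Lemma 8.** For any prescribed colouring of the leaves, at most $\varphi^w$ stable sets satisfy $\partial R\le w$.

*Proof.* Let $\xi=1/\varphi$, so that $\xi+\xi^2=1$. It suffices to show that $\sum_R\xi^{\partial R}\le1$. This sum factors over components, and an isolated leaf contributes 1. So let $H$ be a tree with at least one edge, rooted at a leaf.

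For a non-root vertex $v$, consider the colourings of its subtree that respect the leaf colours and are stable strictly below $v$. Give each bichromatic edge weight $\xi$, and each colouring the product of these weights. Let $r_v$ be the total weight with $v$ red and at most one blue child. Let $r'_v$ be the total weight with $v$ red and no blue child. Define $b_v,b'_v$ symmetrically.

If $v$ has children $u$ and $x$, then
$$r'_v=r_ur_x,\qquad r_v=r_ur_x+\xi(b'_ur_x+r_ub'_x),$$
and symmetrically for blue. These formulas define a symmetric bilinear product $*$ on vectors $(r,r',b,b')$, with nonnegative coefficients.

Leaves have vector $\mathbf r=(1,1,0,0)$ or $\mathbf b=(0,0,1,1)$. With $\mathbf c=(\xi,0,\xi,0)$, we have, coordinatewise,
$$\mathbf r*\mathbf r=\mathbf r,\qquad\mathbf b*\mathbf b=\mathbf b,\qquad\mathbf r*\mathbf b=\mathbf c,$$
$$\mathbf r*\mathbf c\le\xi\mathbf r+\xi^2\mathbf b,\qquad\mathbf b*\mathbf c\le\xi\mathbf b+\xi^2\mathbf r,\qquad\mathbf c*\mathbf c=\xi^2(\mathbf r+\mathbf b).$$
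Since $2\xi^2<1$, induction shows that every vertex's vector is dominated by a convex combination of $\mathbf r,\mathbf b,\mathbf c$.

By symmetry, let the root be red, with child $v$. The required sum is $r_v+\xi b'_v$. This expression is at most 1 on each of $\mathbf r,\mathbf b,\mathbf c$. ∎

### 5.3 The sweep

Let $X_1,\dots,X_m$ be the leaf sets of the components of $G$, again called classes. Let $V_i$ be the set of vertices in components of $H$ that meet $X_i$. Put
$$\Delta=\max_i|V_i|=O(\sqrt n),\qquad w=\frac K2+\sqrt{K\Delta\ln(2m^2)}.$$

Given an order of the classes, renumber them in that order. A *sweep* is a sequence $\varnothing=R_0\subseteq R_1\subseteq\dots\subseteq R_m$, together with partitions $P_i$ of the classes $X_i$, such that:

1. $R_i$ is stable, its leaves are exactly $X_1\cup\dots\cup X_i$, and $\partial R_i\le w$;
2. $R_i\setminus R_{i-1}\subseteq V_i$;
3. $P_i$ has agreeing blocks, is convex on $G$ and $H$, and all vertices of $H[P_i]$ lie in $R_i\setminus R_{i-1}$.

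Its *size* is $\sum_i|P_i|$.

**Lemma 9.** We have $\operatorname{opt}(G,H)\le K$ if and only if some order admits a sweep of size at most $K$.

*Proof.* The sets $R_i\setminus R_{i-1}$ of a sweep are disjoint, so $\bigcup_iP_i$ is an agreement forest.

Conversely, take an agreement forest with at most $K$ blocks. Every block lies in one class, which defines the $P_i$. Grow the spans in $H$ into disjoint connected *territories* covering $V(H)$. Fewer than $K$ edges join different territories. Let $d_i$ count those incident with a territory of class $i$. Then $d_i\le\Delta$ and $\sum_i d_i^2\le2K\Delta$.

*Choosing the order.* Assign the classes independent uniform times in $\{1,\dots,m^2\}$. For a fixed threshold, consider the union of the territories whose classes have times at most that threshold. Each edge between territories lies in the boundary of this union with probability at most $1/2$. Its expected boundary size is therefore at most $K/2$.

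Changing the time of class $i$ changes the boundary size by at most $d_i$. McDiarmid's inequality [12] bounds the probability of exceeding the mean by $\lambda$ by $\exp(-2\lambda^2/\sum_i d_i^2)$. Hence the boundary size exceeds $w$ with probability at most $1/(2m^2)$.

There are $m^2$ thresholds, and the probability that two times coincide is less than $1/2$. So there is an order in which the union $Z_i$ of the territories of the first $i$ classes satisfies $\partial Z_i\le w$ for every $i$.

*Making the sets stable.* Obtain $R_i$ from $Z_i$ in two phases. First, repeatedly remove an internal vertex with at most one neighbour in the set. Then repeatedly add an internal vertex with at least two neighbours in the set. Every step decreases the boundary, and the result is stable. This gives condition 1.

The first phase yields the largest subset in which every internal vertex has at least two neighbours. The second yields the smallest superset closed under the addition rule. Both operations are monotone and act separately on each component of $H$. Since $Z_{i-1}\subseteq Z_i$ and these sets differ only within $V_i$, the $R_i$ are nested and satisfy condition 2.

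Finally, no vertex in the span of a block changes colour. Leaves never change. An internal vertex of a span has two neighbours in that span, so it cannot be the first vertex of the span to change. This gives condition 3. ∎

For each of the $m!=2^{O(n^{3/4}\log n)}$ orders, find a smallest sweep by dynamic programming. At stage $i$, store each reachable set $R_i$ with the least size needed to reach it. By Lemma 8, there are at most $\varphi^w$ such sets. From each, try all subsets of $V_{i+1}$ and all partitions of $X_{i+1}$ that are convex on $G$. There are $2^{O(\sqrt n)}$ choices.

Since $w=K/2+O(n^{3/4}\sqrt{\log n})$, this achieves (9) and proves Theorem 2. ∎

## 6. Reduction to satisfiability: proof of Theorem 3

Assume $n=O(k)$. Call the edge set of each of the following subgraphs of $T_1$ an *obstruction*:

* $T_1[A]$, where $|A|\le4$ and $A$ does not agree;
* $T_1[\{a,b\}]\cup T_1[\{c,d\}]$, where these two paths are disjoint in $T_1$ but the corresponding paths meet in another input tree.

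Deleting an edge set $D$ from $T_1$ gives an agreement forest if and only if $D$ meets every obstruction. Necessity follows from (F1) and convexity. For sufficiency, binary trees are determined by their quartets, or by their triples in the rooted variant, so every block agrees. If two spans met in another tree, two leaf-to-leaf paths through a common vertex would give an obstruction missed by $D$.

There are $O(n^4)$ obstructions, each a union of at most three paths. It remains to handle long paths with short clauses.

Fix $L$. By (F4), there is a set $W$ of $O(n/L)$ vertices such that every component of $T_1-W$ has at most $L$ vertices. Add to $W$ the branch vertices of the subtree spanning $W$; this at most doubles its size. That subtree now divides at $W$ into $O(n/L)$ paths, called *links*, each with at most $L+1$ edges.

Every path of $T_1$ consists of whole links and at most $2L$ other edges. Every obstruction therefore consists of whole links and at most $6L$ other edges.

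For a budget $K$ and each of the $2^{O(n/L)}$ sets $\Lambda$ of links, build a formula with one variable for each edge, indicating membership in $D$. Require that:

* $D$ meets every link in $\Lambda$;
* for each obstruction containing no link in $\Lambda$, the set $D$ contains one of its at most $6L$ other edges;
* $|D|\le K$.

The last condition has a circuit of size $O(n)$, and hence a 3-CNF encoding with $O(n)$ auxiliary variables. The whole formula has width at most $6L$ and $O(n)$ variables.

Any satisfying assignment meets every obstruction. Conversely, a set $D$ of size at most $K$ that meets every obstruction satisfies the formula in which $\Lambda$ is the set of links it meets.

Trying all $K<n$ and all $\Lambda$ takes time $2^{O(n/L)+O(\delta n)}n^{O(1)}$. The constants in the exponent of 2 do not depend on $L$ or $\delta$. Since $n=O(k)$, taking $L$ large and $\delta$ small proves the theorem. ∎

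## 7. What remains open

The example after Theorem 5 shows that the rounding bound is tight. It does not show that $5/4$ is the best possible approximation ratio, and correlated choices between classes might do better. The algorithm of Theorem 2 uses exponential space and has a large subexponential factor, so we make no claim about its practical speed.
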